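\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Fol}{\operatorname{Fol}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Pl}{\operatorname{Pl}}
\newcommand{\wt}{\operatorname{wt}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Foliations of fixed degree]{On foliations of fixed degree on projective spaces of large dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The irreducible components of the space of foliations of codimension $q$ and degree $d$ on $\PP^n$ have been listed only in a few low degrees, and in these degrees the list does not depend on $n$. We prove that, for all $q$, $d$ and $n$, every such foliation is a pull-back, by algebraically independent forms of degree at most $d+1$, of a foliation on a weighted projective space of dimension less than $(q+2)^{2^d}$. We then show that for large $n$ the irreducible components are in natural bijection with those of the space of foliations on one explicit weighted projective space. As applications we obtain several series of components in arbitrary codimension and determine the component of largest dimension.
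\end{abstract}

\maketitle

\section{Introduction}

A theorem of Cerveau and Lins Neto \cite{CL1} states that the space of holomorphic foliations of codimension one and degree two on $\PP^n$ has exactly six irreducible components for every $n\ge3$. The lists in degrees zero and one, due to Jouanolou \cite{J}, are also independent of $n\ge 3$. The same holds in degree one and any codimension $q$ for $n\ge q+2$, see \cite{LPT}. The next cases were taken up in \cite{CLP} and \cite{CM}, where foliations of codimension one and degree three, respectively of degree two and any codimension, are described under the assumption that they are not algebraically integrable.

Here we fix an arbitrary codimension $q$ and an arbitrary degree $d$, and let $n$ grow. The problem is whether essentially new foliations keep appearing, or whether the classification in all large dimensions is governed by a single finite-dimensional space of foliations. We show that the latter is the case. Every foliation is a polynomial pull-back of a foliation on a weighted projective space of dimension less than $(q+2)^{2^d}$. For large $n$, pull-back identifies the irreducible components of the space of foliations on $\PP^n$ with those of the space of foliations on one weighted projective space which depends only on $q$ and $d$. This is a counterpart for foliations of the Babylonian tower theorems of Barth and Van de Ven \cite{BV}.

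The closest general result on foliations is that of Araujo and Druel \cite{AD}. It implies that such a foliation is the pull-back of a foliation on some variety of dimension at most $q+d$ under a rational map. It does not bound the variety or the degree of the map, and so does not describe families. On the algebraic side, Draisma's noetherianity theorem \cite{D} implies that the number of components is bounded in $n$, but it does not identify them. The proof of our explicit bound is elementary. It takes homogeneous parts of Taylor series at a general point, a device used for algebraically dependent polynomials by Kumar and Saraf \cite{KS}, and then lowers degrees in the manner of Ananyan and Hochster \cite{AH}. The identification of the components uses in addition a theorem of Erman, Sam and Snowden \cite{ESS} and a theorem of Bik, Draisma, Eggermont and Snowden \cite{BDES}.

The main theorem leads to a simple sufficient condition for a family of pull-backs to be a component for large $n$. We verify it for pull-backs of weighted foliations by curves and for logarithmic foliations of any codimension and any type. Earlier results of this kind concern rational foliations \cite{GL}, \cite{CPV}, pull-backs from the plane \cite{CLE}, and logarithmic foliations of codimension one \cite{C} or, under a condition on the degrees, of codimension two \cite{G}; see also \cite{CL2}. Unlike ours, those results hold in explicit small dimensions.

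We do not list the components for all $d$. Nor does our proof give a value for the dimension from which the bijection holds; in particular, we do not know whether $n\ge q+2$ always suffices.

\section{Foliations on weighted spaces. Statement of the main result}

We work over $\C$, and all algebraic sets carry their reduced structure. An \emph{arc} in an algebraic set is a $\C[[t]]$-point of it.

A \emph{weighted space} is an affine space $A$ with coordinates $y_1,\dots,y_m$ of positive integer weights $w_1,\dots,w_m$. We give $dy_i$ the weight $w_i$ and $\partial/\partial y_i$ the weight $-w_i$, and we put $R=\sum w_iy_i\,\partial/\partial y_i$. The symbol $\C^N$ stands for the weighted space with all weights equal to $1$. If $B$ is another weighted space, $\Hom(B,A)$ is the vector space of polynomial maps $f=(f_1,\dots,f_m)$ such that $f_i$ is homogeneous of weight $w_i$.

Throughout the paper $q\ge1$ and $d\ge0$ are fixed, and
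$$
p:=q+1,\qquad D:=d+q+1 .
$$
A \emph{foliation} on the weighted projective space $\PP(A)$ is given, up to a scalar, by a nonzero polynomial $q$-form $\omega$ of weight $D$ on $A$ such that
\begin{itemize}
\item[(a)] $\iota_R\omega=0$;
\item[(b)] near any point where $\omega\neq0$ one has $\omega=u\,dG_1\wedge\dots\wedge dG_q$ with holomorphic functions $u,G_1,\dots,G_q$;
\item[(c)] the coefficients of $\omega$ have no common factor.
\end{itemize}
We denote the set of these foliations by $\Fol(A)$. Thus $\Fol(\C^{n+1})$ is the usual space of foliations of codimension $q$ and degree $d$ on $\PP^n$.

It is convenient to replace $\omega$ by $d\omega$. Let $Z(A)$ be the set of closed polynomial $p$-forms of weight $D$ on $A$ whose value at every point is decomposable (possibly zero). Recall that $\theta\in\wedge^pE$ is decomposable if and only if
$$
\Pl(\theta):=\sum_i\iota_{e_i^*}\theta\otimes(e_i\wedge\theta)\in\wedge^{p-1}E\otimes\wedge^{p+1}E
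$$
vanishes, where $\{e_i\}$ is a basis of $E$. The quadratic map $\Pl$ is functorial in $E$. Hence $Z(A)$ is an affine cone, and $f^*Z(A)\subset Z(B)$ for $f\in\Hom(B,A)$. By Lemma \ref{dictionary} of the appendix, the map $\omega\mapsto d\omega$ identifies $\Fol(A)$ with the projectivization of an open subset $Z^\circ(A)$ of $Z(A)$.

Let $A_M$ be the weighted space with $M$ coordinates of each of the weights $1,2,\dots,d+1$. Our main result is the following.

\begin{theorem}\label{main}
{\rm (i)} For any $n$ and any $[\omega]\in\Fol(\C^{n+1})$ there exist algebraically independent forms $f_1,\dots,f_m$ of degrees at most $d+1$, with
$$
m<(q+2)^{2^d},
$$
and a foliation $[\eta]$ on $\PP(\deg f_1,\dots,\deg f_m)$ such that $\omega=f^*\eta$.

{\rm (ii)} Let $M\ge(q+2)^{2^d}$. There exists $n_0$ with the following property. For $n\ge n_0$ and any irreducible component $W$ of $\Fol(A_M)$, the closure of the set of foliations
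$$
[f^*\eta],\qquad [\eta]\in W,\quad f\in\Hom(\C^{n+1},A_M),
$$
is an irreducible component of $\Fol(\C^{n+1})$, and this defines a bijection between the irreducible components of $\Fol(A_M)$ and those of $\Fol(\C^{n+1})$.
\end{theorem}

Note that $\omega=f^*\eta$ is an equality of polynomial forms: no common factor is cancelled.

\section{Proof of the main theorem}

\subsection{Preliminaries on Taylor series}
Let $B$ be a weighted space and let $\varphi$ be a germ of a holomorphic function or differential form at a point $b\in B$. We denote by $\varphi^{[k]}$ the part of weight $k$ of the Taylor series of $\varphi(b+y)$. It is a polynomial function, respectively a polynomial form, on $B$. We have
$$
(d\varphi)^{[k]}=d(\varphi^{[k]}),\qquad
(\varphi\wedge\psi)^{[k]}=\sum_{i+j=k}\varphi^{[i]}\wedge\psi^{[j]} .
$$
If $\varphi$ is itself polynomial and homogeneous of weight $e$, then $\varphi^{[e]}=\varphi$ and $\varphi^{[k]}=0$ for $k>e$, whatever the point $b$.

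\begin{lemma}\label{taylor}
For any $\theta\in Z(B)$ there exist homogeneous polynomials $F_{ik}$ of weight $k$, where $1\le i\le p$ and $1\le k\le d+1$, such that
\begin{equation}\label{expansion}
\theta=\sum_{k_1+\dots+k_p=D}dF_{1k_1}\wedge\dots\wedge dF_{pk_p}.
\end{equation}
\end{lemma}

\begin{proof}
We may assume that $\theta(b)\ne0$ for some $b$. By Lemma \ref{normalform}, $\theta=dF_1\wedge\dots\wedge dF_p$ near $b$ with holomorphic germs $F_i$. Take the parts of weight $D$ and put $F_{ik}=F_i^{[k]}$. Only the terms with all $k_i\ge1$ contribute, and in these terms $k_i\le D-q=d+1$.
\end{proof}

\begin{lemma}\label{independence}
Consider a list of homogeneous polynomials on $B$ of weights $1,\dots,e$, with at most $r\ge1$ entries of each weight. Then its entries lie in a subalgebra of $\C[B]$ generated by fewer than $(r+1)^{2^{e-1}}$ algebraically independent homogeneous polynomials of weights at most $e$.
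\end{lemma}

\begin{proof}
Arrange the list as $g_1,g_2,\dots$ with nondecreasing weights. Suppose that it is algebraically dependent. Let $j$ be minimal such that $g_1,\dots,g_j$ are dependent, and put $k=\wt g_j$. The implicit function theorem, applied to the minimal polynomial of $g_j$ over $\C(g_1,\dots,g_{j-1})$, gives
$$
g_j=\varphi(g_1,\dots,g_{j-1})
$$
near a general point $b\in B$, with $\varphi$ holomorphic. Taking the parts of weight $k$, we see that $g_j$ is a polynomial in the $g_i^{[l]}$ with $i<j$ and $1\le l\le\wt g_i$. For $l=\wt g_i$ we have $g_i^{[l]}=g_i$.

We now delete $g_j$ from the list and adjoin the $g_i^{[l]}$ with $i<j$ and $1\le l<\wt g_i$. We call this a \emph{move of weight} $k$. The algebra generated by the new list contains the old list, and all adjoined entries have weight less than $k$. We perform moves as long as the list is algebraically dependent.

Let $m_l$ be the total number of entries of weight at least $l$ which are ever placed on the list. Then $m_e\le r$. An entry of weight $l$ can be adjoined only by a move of weight greater than $l$. There are at most $m_{l+1}$ such moves, as each deletes an entry of weight greater than $l$. Each of them adjoins at most $m_{l+1}-1$ entries of weight $l$. Therefore
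$$
m_l\le m_{l+1}+r+m_{l+1}(m_{l+1}-1)=m_{l+1}^2+r .
$$
Since $(a-1)^2+r\le a^2-1$ for $a\ge r+1$, induction gives $m_{e-i}\le(r+1)^{2^i}-1$. In particular, the process stops. The final list is algebraically independent and has at most $m_1$ entries.
\end{proof}

\subsection{Proof of Theorem \ref{main}(i)}
For later use we allow an arbitrary weighted source.

\begin{proposition}\label{model}
Let $\theta\in Z(B)$. Then $\theta=f^*\theta'$, where $A$ is a weighted space of dimension less than $(q+2)^{2^d}$ with weights at most $d+1$, the map $f\in\Hom(B,A)$ is dominant, and $\theta'\in Z(A)$.
\end{proposition}

\begin{proof}
Apply Lemma \ref{independence}, with $r=p$ and $e=d+1$, to the polynomials $F_{ik}$ of Lemma \ref{taylor}. We obtain a dominant map $f:B\to A$, with $A$ as required, such that $F_{ik}=f^*F'_{ik}$ for homogeneous polynomials $F'_{ik}$ on $A$. Define $\theta'$ by (\ref{expansion}) with $F'_{ik}$ in place of $F_{ik}$. Then $\theta'$ is closed and $f^*\theta'=\theta$. Since $f$ is generically a submersion, $f^*$ is injective on covariant tensors. Hence $\Pl(\theta)=0$ implies $\Pl(\theta')=0$.
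\end{proof}

If $\theta=d\omega\in Z^\circ(\C^{n+1})$, then $\theta'\in Z^\circ(A)$ by Lemma \ref{dictionary}(ii), and $\omega=f^*\eta$ for $\eta=\iota_R\theta'/D$. This proves (i). \qed

\begin{remark}
The argument applies to any homogeneous polynomial covariant tensor $\tau$ of weight $D$ which, near some point, is the pull-back of a holomorphic tensor under a map $(F_1,\dots,F_r)$. Indeed, $\tau=\tau^{[D]}$ is then a polynomial expression in the $F_i^{[k]}$ and $dF_i^{[k]}$, $1\le k\le D$. So $\tau$ is the pull-back of a polynomial tensor by fewer than $(r+1)^{2^{D-1}}$ algebraically independent forms. This covers webs, and also, by Darboux's theorem, Pfaff forms of bounded class.
\end{remark}

\subsection{Forms in infinitely many variables}
Put
$$
\mathbf{S}=\bigoplus_{e\ge0}\varprojlim_N\C[x_1,\dots,x_N]_e,\qquad
\mathbf{Z}=\varprojlim_N Z(\C^N),
$$
the limits being taken with respect to restriction to $\C^{N-1}\subset\C^N$. By a morphism from a curve to such a limit of varieties we mean a compatible system of morphisms. We need the following two theorems.

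\smallskip
(P) \emph{Any set of homogeneous elements of $\mathbf{S}_+$ which maps to a basis of $\mathbf{S}_+/\mathbf{S}_+^2$ is algebraically independent and generates $\mathbf{S}$} \cite{ESS}.

\smallskip
(C) \emph{Let $P$ be a polynomial functor of finite degree. Let $X_N\subset P(\C^N)^*$ be irreducible closed subvarieties such that pull-back by any linear map $\C^{N'}\to\C^N$ sends $X_N$ to $X_{N'}$, so that $\varprojlim X_N$ is an irreducible $\mathbf{GL}$-variety. Then any two points of $\varprojlim X_N$ lie in the image of a morphism from a smooth irreducible curve} \cite{BDES}.

\smallskip
Let $h$ be a finite sequence of homogeneous elements of $\mathbf{S}_+$, and let $B(h)$ be the weighted space whose weights are their degrees. By restriction we get maps $h_N\in\Hom(\C^N,B(h))$, and hence a pull-back map $h^*:Z(B(h))\to\mathbf{Z}$. We call $h$ \emph{free} if its terms are linearly independent modulo $\mathbf{S}_+^2$.

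If $h$ is free, then $h_N$ is dominant for large $N$. Indeed, the kernels of the homomorphisms $h_N^*$ form a decreasing chain of prime ideals of $\C[B(h)]$. This chain stabilizes, and its intersection is zero by (P).

Free sequences exist with any prescribed degrees: take sums $\sum_{j\in J}x_j^e$ over pairwise disjoint infinite sets $J$. For $e=1$ the independence is clear. For $e\ge2$, a nontrivial linear combination of such sums restricts to forms with an isolated critical point in arbitrarily many variables. A sum of $s$ products of forms of positive degree, on the other hand, has a critical locus of codimension at most $2s$.

\begin{lemma}\label{approximation}
Let $c:C\to\mathbf{Z}$ be a morphism from a smooth curve, let $o\in C$ be a point with $c(o)\ne0$, and let $c(t)$ be the expansion of $c$ in a local parameter at $o$. Let $f$ be a free sequence. Then for every $r\ge1$ there exist a free sequence $h$ containing $f$ and an arc $\theta(t)$ in $Z(B(h))$ such that
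$$
c(t)\equiv h^*\theta(t)\pmod{t^r}.
$$
\end{lemma}

\begin{proof}
After renumbering the variables, we may assume that the coefficient of $dx_1\wedge\dots\wedge dx_p$ in $c(o)$ is nonzero at a point $b$ of some $\C^{N_0}$, $N_0\ge p$. Apply Lemma \ref{normalform} at $b$ on each $\C^N$, $N\ge N_0$. The resulting germs $F_i(x,t)$ are compatible with restriction. Hence their Taylor components in $x$ define power series $F_{ik}(t)\in\mathbf{S}_k[[t]]$, and (\ref{expansion}) expresses $c(t)$ in terms of these series.

By (P), $f$ extends to a set $\Xi$ of algebraically independent homogeneous generators of $\mathbf{S}$. For a finite subset $h\subset\Xi$, let $F^h_{ik}(t)\in\C[B(h)]_k[[t]]$ be obtained from $F_{ik}(t)$ by setting the generators in $\Xi\smallsetminus h$ equal to zero in each coefficient. Put
$$
\theta^h(t)=\sum_{k_1+\dots+k_p=D}dF^h_{1k_1}(t)\wedge\dots\wedge dF^h_{pk_p}(t).
$$
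This is a closed form on $B(h)$ with coefficients in $\C[[t]]$. Only finitely many generators occur in the $F_{ik}(t)$ modulo $t^r$. If $h$ contains all of them, then $h^*\theta^h(t)\equiv c(t)\pmod{t^r}$. Since $h_N$ is dominant for large $N$, this gives $\Pl(\theta^h(t))\equiv0\pmod{t^r}$.

For $h\subset h'$, the form $\theta^h(t)$ is the restriction of $\theta^{h'}(t)$ to the coordinate subspace $B(h)\subset B(h')$. Letting $r$ and $h'$ grow, we conclude that $\Pl(\theta^h(t))=0$ for every finite $h$. Thus $\theta^h(t)$ is an arc in $Z(B(h))$, and any sufficiently large $h$ has the required property.
\end{proof}

For constant $c$ the lemma is a tower theorem: every point of $\mathbf{Z}$ is the pull-back of a form on a finite-dimensional weighted space by a free sequence.

\subsection{Proof of Theorem \ref{main}(ii)}\label{proofii}
For an irreducible closed subset $W\subset Z(A)$ and a weighted space $B$, put
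$$
W(B):=\overline{\{f^*\theta\ |\ f\in\Hom(B,A),\ \theta\in W\}}\subset Z(B).
$$
This set is irreducible, and $g^*W(B)\subset W(B')$ for any $g\in\Hom(B',B)$. If $W$ is an irreducible component of $Z(A)$, then $W(A)=W$.

In the rest of this subsection $W$ and $W'$ denote irreducible components of $Z(A_M)$. The space $A$ of Proposition \ref{model} is a direct factor of $A_M$. Hence
\begin{equation}\label{cover}
Z(B)=\bigcup_WW(B)\qquad\text{for every }B.
\end{equation}
We claim that, for $W\ne W'$ and large $N$, the set $W(\C^N)$ is not contained in $W'(\C^N)$. Restriction maps $W(\C^{N+1})$ onto $W(\C^N)$. So, if the claim fails, then $W(\C^N)\subset W'(\C^N)$ for all $N$. Assume this, and denote by $\mathbf{W}\subset\mathbf{W}'$ the two inverse limits.

\smallskip
\emph{Step 1: $\mathbf{W}=\mathbf{W}'$.}
Choose $\theta_0\in W$ lying on no other component of $Z(A_M)$. The components are cones, so $\theta_0\ne0$. Choose a free sequence $f$ with $B(f)=A_M$. Then $0\ne f^*\theta_0\in\mathbf{W}\subset\mathbf{W}'$. Let $\xi\in\mathbf{W}'$ be arbitrary. By (C) there is a morphism $c:C\to\mathbf{W}'$ from a smooth irreducible curve such that $c(o)=f^*\theta_0$ for some $o\in C$, and $\xi\in c(C)$.

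Fix $r$, and take $h$ and $\theta(t)$ as in Lemma \ref{approximation}. Put $B=B(h)$ and let $\pi:B\to A_M$ be the projection. Since $h^*$ is injective, $\theta(0)=\pi^*\theta_0$. Restricting to $A_M\subset B$, we see that $W(B)$ is the only member of the union (\ref{cover}) which contains $\theta(0)$. As $\C[[t]]$ is a domain, $\theta(t)$ is an arc in $W(B)$. Therefore $h_N^*\theta(t)$ is an arc in $W(\C^N)$ for every $N$.

It follows that every equation of $W(\C^N)$ vanishes on $c(t)$ modulo $t^r$. Since $r$ is arbitrary and $C$ is irreducible, $c(C)\subset\mathbf{W}$. Hence $\xi\in\mathbf{W}$. Consequently $W(\C^N)=W'(\C^N)$ for all $N$.

\smallskip
\emph{Step 2: $W=W'$.}
Take $N$ large. Both maps
$$
\Hom(\C^N,A_M)\times W\to W(\C^N),\qquad \Hom(\C^N,A_M)\times W'\to W(\C^N)
$$
are dominant. So for a general pair $(f,\theta)$ in the first product there are $g\in\Hom(\C^N,A_M)$ and $\theta'\in W'$ with $f^*\theta=g^*\theta'$. Apply Lemma \ref{independence} to the components of $f$ and $g$ together. We obtain
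$$
f=\varphi\circ h,\qquad g=\psi\circ h,
$$
where $h:\C^N\to B$ is dominant and $\dim B<(2M+1)^{2^d}$. Hence $\varphi^*\theta=\psi^*\theta'$. By Lemma \ref{general} there is $s\in\Hom(A_M,B)$ with $\varphi\circ s=\mathrm{id}$. Then
$$
\theta=(\psi\circ s)^*\theta'\in W'(A_M)=W'.
$$
As $\theta$ is general in $W$, this contradicts $W\neq W'$, and the claim is proved.

\smallskip
By the claim and (\ref{cover}), for large $N$ the map $W\mapsto W(\C^N)$ is a bijection between the irreducible components of $Z(A_M)$ and those of $Z(\C^N)$. By Lemma \ref{dictionary}(ii), for $N\ge2\dim A_M$ the set $W$ meets $Z^\circ(A_M)$ if and only if $W(\C^N)$ meets $Z^\circ(\C^N)$. This proves (ii). \qed

\section{Families of pull-backs which form components}

In this section $A$ is a weighted space with weights at most $d+1$.

\subsection{A sufficient condition}
For $\theta\in Z(A)$, let $U\subset A$ be the open set where $\theta\ne0$, and let $T$ be the bundle on $U$ of tangent vectors $v$ with $\iota_v\theta=0$. The Zariski cohomology of $T$ is graded by weight. The lifting of vector fields in the next proof is in the spirit of Cukierman and Pereira \cite{CP}.

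\begin{proposition}\label{criterion}
Let $\Lambda\subset Z(A)$ be closed and irreducible, and let $\theta\in\Lambda\cap Z^\circ(A)$. Assume that

{\rm (1)} $A\smallsetminus U$ has codimension at least $3$, and $H^1(U,T)$ vanishes in negative weights;

{\rm (2)} every arc in $Z(A)$ through $\theta$ lies in $\Lambda(A)$.

\noindent Then $\Lambda(\C^{n+1})$ defines an irreducible component of $\Fol(\C^{n+1})$ for all large $n$.
\end{proposition}

\begin{proof}
Take $M\ge(q+2)^{2^d}$ so large that $A_M=A\times A'$, and let $\pi$ be the projection to $A$. We show that any arc $\theta(t)$ in $Z(A\times A')$ through $\pi^*\theta$ becomes the pull-back under $\pi$ of an arc in $Z(A)$, after a homogeneous change of coordinates over $\C[[t]]$ which is the identity modulo $t$. We use induction on $\dim A'$.

Let $u$ be a coordinate on $A'$, and put $U'=U\times A'$. The kernel $T_r$ of $\theta(t)$ modulo $t^r$ is a subbundle of the relative tangent bundle of $U'\times\operatorname{Spec}\C[t]/(t^r)$. There are exact sequences
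$$
0\to T_1\to T_{r+1}\to T_r\to0,\qquad T_1=\pi^*T\oplus\mathcal{O}_{U'}^{\oplus\dim A'}.
$$
By (1) we have $H^1(U,\mathcal{O}_U)=0$, and $H^1(U',T_1)=H^1(U,T)\otimes\C[A']$ vanishes in negative weights. Thus $\partial/\partial u$ lifts successively to homogeneous sections of all $T_r$, and these extend to $A\times A'$. In the limit we get a polynomial vector field $v$ over $\C[[t]]$, of weight $-\wt u$, with $\iota_v\theta(t)=0$.

The function $v(u)$ has weight zero and is a unit of $\C[[t]]$, so we may assume that $v(u)=1$. Replace each coordinate $y\ne u$ by the finite sum $\sum_k(-u)^kv^k(y)/k!$. The new coordinates agree with the old ones modulo $t$, and in them $v=\partial/\partial u$. Since $\theta(t)$ is closed and $\iota_v\theta(t)=0$, it involves neither $u$ nor $du$. This completes the induction step.

By (2), every arc in $Z(A_M)$ through $\pi^*\theta$ now lies in $\Lambda(A_M)$. Any two points of an irreducible variety lie on an irreducible curve, so $\Lambda(A_M)$ is an irreducible component $W$ of $Z(A_M)$. Clearly $W(\C^{n+1})=\Lambda(\C^{n+1})$, and Theorem \ref{main}(ii) applies.
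\end{proof}

Note that the vanishing in (1) follows from the codimension condition if $T$ is trivial.

\subsection{Pull-backs of foliations by curves}

\begin{corollary}
Let $\dim A=q+2$. Suppose that there is $[\eta]\in\Fol(A)$ such that the zero set of $d\eta$ has codimension at least $3$. Then, for large $n$, the pull-backs of foliations in $\Fol(A)$ are dense in an irreducible component of $\Fol(\C^{n+1})$.
\end{corollary}

\begin{proof}
Every $p$-form on $A$ is the contraction of the volume form with a vector field. Hence $Z(A)$ is a vector space, and $T$ is trivial. Apply Proposition \ref{criterion} with $\Lambda=Z(A)$ and $\theta=d\eta$.
\end{proof}

\subsection{Logarithmic foliations}
Let $w_1+\dots+w_m=D$ with positive integers $w_i$ and $m\ge q+1$. A foliation on $\PP^n$ is \emph{logarithmic of type} $(w_1,\dots,w_m)$ if it is given by
$$
\omega=f_1\cdots f_m\,\lambda_1\wedge\dots\wedge\lambda_q,\qquad
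\lambda_j=\sum_ia_{ji}\frac{df_i}{f_i},
$$
where $\deg f_i=w_i$, $a_{ji}\in\C$ and $\sum_ia_{ji}w_i=0$.

\begin{theorem}\label{log}
For any codimension and any type, and for large $n$, the logarithmic foliations are dense in an irreducible component of $\Fol(\C^{n+1})$.
\end{theorem}

\begin{proof}
Let $A$ have the weights $w_1,\dots,w_m$, and put $\sigma=\sum dy_i/y_i$. Let $\mathfrak{g}$ be the Lie algebra of vector fields of weight zero on $A$, and let $\mathfrak{t}\subset\mathfrak{g}$ be spanned by the fields $y_i\,\partial/\partial y_i$. For $f_i=y_i$, the forms $d\omega$ make up the set
$$
\Lambda=\{y_1\cdots y_m\,\mu\ |\ \mu\in\wedge^p\mathfrak{t}^*\text{ decomposable},\ \sigma\wedge\mu=0\}.
$$
Put $k=m-p$. A general $\theta\in\Lambda$ lies in $Z^\circ(A)$ and is a constant multiple of $\iota_{v_1}\cdots\iota_{v_k}(dy_1\wedge\dots\wedge dy_m)$, where $v_1,\dots,v_k$ are general elements of $\ker\sigma\subset\mathfrak{t}$. It vanishes exactly at the points with fewer than $k$ nonzero coordinates. This set is empty or has codimension $p+1\ge3$, and the $v_j$ trivialize $T$. So condition (1) of Proposition \ref{criterion} holds.

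We check (2). If $k=0$, then $Z(A)=\Lambda$. Let $k\ge1$, and let $\theta(t)$ be an arc through $\theta$. Since $H^1(U,T)=0$, the $v_j$ lift, as in the proof of Proposition \ref{criterion}, to fields $v_j(t)\in\mathfrak{g}[[t]]$ which form a basis of the kernel of $\theta(t)$ on $U$ modulo every power of $t$. Regular functions of weight zero on $U$ are constant. Hence
\begin{equation}\label{contraction}
\theta(t)=a(t)\,\iota_{v_1(t)}\cdots\iota_{v_k(t)}(dy_1\wedge\dots\wedge dy_m),\qquad a(t)\in\C[[t]]^*.
\end{equation}
For the same reason, and because the kernel of a closed form is involutive, the $\C[[t]]$-span $\mathfrak{h}$ of the $v_j(t)$ is a Lie algebra.

The weights of $\mathfrak{t}$ on $\mathfrak{g}/\mathfrak{t}$ are nonzero and vanish on $R$, whereas $\sigma(R)=D$. So none of them is a multiple of $\sigma$, and $\operatorname{ad}v_1$ is invertible on $\mathfrak{g}/\mathfrak{t}$. Applying successively automorphisms $\exp(t^r\xi_r)$ with $\xi_r\in\mathfrak{g}$, we may therefore assume that $v_1(t)\in\mathfrak{t}[[t]]$. The operator $\operatorname{ad}v_1(t)$ is zero modulo $t$ on $\mathfrak{h}$ and is invertible on $(\mathfrak{g}/\mathfrak{t})[[t]]$. Hence the projection $\mathfrak{h}\to(\mathfrak{g}/\mathfrak{t})[[t]]$, which commutes with it, is zero. By (\ref{contraction}), $\theta(t)=y_1\cdots y_m\,\mu(t)$ with $\mu(t)\in\wedge^p\mathfrak{t}^*[[t]]$ decomposable. Finally, $d\theta(t)=0$ gives $\sigma\wedge\mu(t)=0$. Thus the original arc lies in $\Lambda(A)$.
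\end{proof}

\begin{remark}
This example shows that at least $D=d+q+1$ forms may be needed in Theorem \ref{main}(i). Take $A=\C^D$, and choose the $v_j$ so that their span contains no nonzero integer vector. If $\theta$ were pulled back from a space of dimension less than $D$, some algebraic curve in $(\C^*)^D$ would be tangent to this span. The residues of the forms $dy_i/y_i$ at a suitable point at infinity of the curve would then give a nonzero integer vector in the span.
\end{remark}

\subsection{The component of largest dimension}

\begin{proposition}
Let $d\ge1$. For large $n$, the logarithmic component of type $(1,\dots,1,d+1)$, with $q$ entries equal to $1$, is the unique component of $\Fol(\C^{n+1})$ of largest dimension. Its dimension is asymptotic to $n^{d+1}/(d+1)!$, and all other components have dimension $O(n^d)$.
\end{proposition}

\begin{proof}
Suppose that $\theta\in Z(A_M)$ involves a coordinate $y$ of weight $d+1$. For reasons of weight, $\alpha=\iota_{\partial/\partial y}\theta$ is a nonzero constant $q$-form in the coordinates of weight one. As a contraction of a decomposable form, $\alpha$ is decomposable and divides $\theta$. So we may write $\alpha=dx_1\wedge\dots\wedge dx_q$ and $\theta=\gamma\wedge\alpha$. The polynomial $1$-form $\gamma$ is closed on the fibres of $(x_1,\dots,x_q)$. Hence $\theta=dG\wedge\alpha$ with $G$ of weight $d+1$, that is, $\theta$ is of the stated type.

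Consequently, on every other component of $Z(A_M)$ only the coordinates of weight at most $d$ occur, and the pull-backs to $\C^{n+1}$ depend on $O(n^d)$ parameters. On the other hand, on $\C^{n+1}$ the kernel of the map $G\mapsto dG\wedge dx_1\wedge\dots\wedge dx_q$ has dimension independent of $n$. This gives the asymptotic formula.
\end{proof}

\section{Appendix}

We prove here three elementary facts which were used above. The first two are essentially well known, cf.\ \cite{M}.

\begin{lemma}\label{dictionary}
{\rm (i)} The maps $\omega\mapsto d\omega$ and $\theta\mapsto\iota_R\theta/D$ are mutually inverse bijections between the set of $q$-forms of weight $D$ on $A$ satisfying {\rm (a)}, {\rm (b)} and the set $Z(A)$. The nonzero forms satisfying {\rm (c)} correspond to an open subset $Z^\circ(A)$.

{\rm (ii)} If $\theta\in Z(A)$ and $f^*\theta\in Z^\circ(B)$ for some $f\in\Hom(B,A)$, then $\theta\in Z^\circ(A)$. For $N\ge2\dim A$ there exists $f\in\Hom(\C^N,A)$ such that $f^*Z^\circ(A)\subset Z^\circ(\C^N)$.
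\end{lemma}

\begin{proof}
(i) Cartan's formula $\iota_Rd+d\iota_R=D$ shows that the two maps are inverse bijections between $q$-forms satisfying (a) and closed $p$-forms. Condition (b) implies that $d\omega$ is decomposable. Conversely, let $\theta\in Z(A)$ and $\omega=\iota_R\theta/D$. Near a point where $\omega\ne0$ we have $\omega=\alpha_1\wedge\dots\wedge\alpha_q$ with $1$-forms $\alpha_i$ dividing $\theta=d\omega$. Then $d\alpha_i\wedge\omega=\alpha_i\wedge d\omega=0$, and (b) follows from the Frobenius theorem. The forms violating (c) make up a closed set, since its projectivization is the image of a finite union of products of projective spaces under multiplication.

(ii) A common factor of the coefficients of $\iota_R\theta$ pulls back to a common factor of the coefficients of $f^*\iota_R\theta=\iota_Rf^*\theta$, or to zero. For the second statement take $f_i=x_{2i-1}^{w_i}+x_{2i}^{w_i}$. This map is flat, and it is a submersion outside a subset of codimension at least two.
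\end{proof}

\begin{lemma}\label{normalform}
Let $\theta(t)$ be a holomorphic family of closed decomposable $p$-forms near $b\in\C^N$, for $t$ near $0$. Assume that the restriction of $\theta(0)$ to $\Pi=b+(\C^p\times0)$ does not vanish at $b$. Then
$$
\theta(t)=d_xF_1\wedge\dots\wedge d_xF_p
$$
for holomorphic germs $F_i(x,t)$ at $(b,0)$. These germs can be chosen so that their formation commutes with restriction to linear subspaces containing $\Pi$.
\end{lemma}

\begin{proof}
The kernel of $\theta(t)$ is an involutive distribution transversal to $\Pi$. By the Frobenius theorem with parameters, it has unique first integrals $G_1,\dots,G_p$ which restrict to $x_1-b_1,\dots,x_p-b_p$ on $\Pi$. Being closed, $\theta(t)$ descends to the local leaf space. So $\theta(t)=u(G,t)\,d_xG_1\wedge\dots\wedge d_xG_p$, where $u$ is the coefficient of $\theta(t)|_\Pi$. Put $F_1=\int_0^{G_1}u(s,G_2,\dots,G_p,t)\,ds$ and $F_i=G_i$ for $i\ge2$. Compatibility with restriction follows from the uniqueness of the $G_i$.
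\end{proof}

\begin{lemma}\label{general}
Fix a weighted space $A$ and an integer $\beta$. For large $N$, a general $f\in\Hom(\C^N,A)$ has the following property: if $f=\varphi\circ h$ with $h\in\Hom(\C^N,B)$, $\varphi\in\Hom(B,A)$ and $\dim B\le\beta$, then $\varphi\circ s=\mathrm{id}$ for some $s\in\Hom(A,B)$.
\end{lemma}

\begin{proof}
If the differential of $\varphi$ at the origin is surjective, the components of $\varphi$ are part of a system of homogeneous coordinates on $B$, and $s$ exists. Otherwise, for some $e$, a nontrivial linear combination of the components of $\varphi$ of weight $e$ has no linear term. The same combination of the components of $f$ is then a polynomial in at most $\beta$ forms of degree less than $e$. Such polynomials depend on $O(N^{e-1})$ parameters, and the linear combination on a bounded number of parameters. The space of forms of degree $e$ has dimension $\binom{N+e-1}{e}$. Hence, for large $N$, these $f$ lie in a proper closed subset of $\Hom(\C^N,A)$.
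\end{proof}

\end{document}
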